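\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\Ga}{{\mathbf G}_{\mathrm a}}
\newcommand{\Gm}{{\mathbf G}_{\mathrm m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\sub}{\subseteq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheoremstyle{mythm}{}{}{\itshape}{}{\bfseries}{}{ }%
  {\thmnumber{#2.\hspace{1.5mm}}\thmname{#1}\thmnote{ #3}.}
\theoremstyle{mythm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}

\title[Commuting endomorphisms and $\Lambda$-curves]
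{Commuting endomorphisms of curves and $\Lambda$-structures over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Ritt's theorem on commuting rational functions to every
characteristic, with no hypothesis of tameness or separability. Two commuting
endomorphisms of a curve, of degree at least $2$, have a common iterate, or are
related through the Frobenius map of a model over a finite field, or come from
affine maps of a one-dimensional algebraic group. We deduce that a curve over a
global function field with commuting Frobenius lifts is either geometrically
constant or a quotient of a Drinfeld module with complex multiplication. Over a
complete base, only the first case occurs.
\end{abstract}

\maketitle

\section*{Introduction}

A $\Lambda$-structure on a flat $\bZ$-scheme is a family of commuting
endomorphisms $\psi_p$, indexed by the primes, such that $\psi_p$ reduces to the
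Frobenius map modulo $p$. Borger and de Smit~\cite{BdS} showed that the reduced
finite examples all come from roots of unity, and they suggested that finitely
generated $\Lambda$-rings in general should be subject to strong arithmetic
restrictions. The next case is that of curves. Here Clauwens~\cite{Clauwens}
showed that the affine line over $\bZ$ has only two $\Lambda$-structures, given
by the power maps and the Chebyshev polynomials. His argument rests on Ritt's
theorem~\cite{Ritt} on commuting rational functions over $\bC$.

The definition also makes sense with a curve over a finite field in place of
$\Spec\,\bZ$. Borger~\cite{Borger} considered this setting in order to test his
proposal that a $\Lambda$-structure is a descent datum to an absolute base, which
here ought to be the field of constants. Constant families have
$\Lambda$-structures, and so do certain Drinfeld modules of rank one. To decide
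whether there are other $\Lambda$-curves, one needs Ritt's theorem in
characteristic $p$, and in its least favourable case: all the degrees are powers
of $p$, and the maps are wildly ramified or inseparable. Our main aim is to prove
Ritt's theorem with no restriction on the characteristic or on the maps.

Let $k$ be an algebraically closed field. Curves over $k$ will be smooth,
projective and connected, and maps between them will be non-constant. Let $G$ be
$\Ga$, $\Gm$ or an elliptic curve, and let $\bar G$ be the curve that contains it.
An \emph{affine map} of $G$ is a non-zero group endomorphism followed by a
translation. A \emph{uniformization} of a curve $X$ is a map $\pi\colon\bar G\to X$
that identifies $X$ with the quotient of $\bar G$ by a finite group of affine
automorphisms. An endomorphism $h$ of $X$ is \emph{affine for $\pi$} if
$h\pi=\pi a$ for some affine map $a$. On $\bP^1$, this gives the power, Chebyshev
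and Latt\`es maps and, in characteristic $p$, the additive polynomials and their
quotients by roots of unity (compare~\cite{Bridy}).

\begin{thm}
\label{thm-A}
Let $f$ and $g$ be commuting endomorphisms of a curve $X$ over $k$, both of degree
at least $2$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] We have $f^m=g^n$ for some $m,n\geq 1$.
\item[(b)] The triple $(X,f,g)$ has a model over a finite subfield of $k$ whose
Frobenius endomorphism $\Phi$ satisfies $f^mg^n=\Phi$ for some $m,n\in\bZ$.
\item[(c)] There is a uniformization of $X$ for which both $f$ and $g$ are affine.
\end{enumerate}
\end{thm}

In (b), negative powers are to be moved to the other side of the equation. This
case cannot be omitted, since any $f$ defined over a finite field commutes with
$f\Phi$. The additive group cannot be omitted from (c) either. For example, if
$t$ is transcendental over $\bF_p$, then $x^p+tx$ and $x^p+(t+1)x$ commute and
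satisfy neither (a) nor (b). As in Ritt's theorem, we do not list the pairs that
satisfy (a) or (b).

In characteristic zero, theorem~\ref{thm-A} is Ritt's. Eremenko~\cite{Eremenko}
gave a proof by complex dynamics, and Pakovich~\cite{Pakovich-comm} and
Beaumont~\cite{Beaumont} have studied the structure of centralizers. In
characteristic $p$, Zannier~\cite{Zannier} extended Ritt's second theorem on
polynomial decompositions, which applies to separable polynomials of coprime
degrees. We know of no earlier classification of commuting pairs whose degrees are
powers of $p$.

In the first section, we collect some facts about Frobenius maps and affine maps.
In the second, we prove theorem~\ref{thm-A}. The proof is elementary and is the
same in all characteristics. We show that the exponents $(m,n)$ for which
$f^mg^n$ defines a map, at least on a finite cover of $X$, fill out a rational
cone. A map on the boundary of this cone either has separable degree $1$ or lifts
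to Galois covers of unbounded degree, and in the second case it is affine. The idea of
bounding the genus of a Galois closure to which a map lifts comes from the work of
Pakovich~\cite{Pakovich-semi} on semiconjugacies over $\bC$. The cone was suggested
by Willis's theory~\cite{Willis} of commuting automorphisms of totally disconnected
groups, whose relation to difference fields was found by Chatzidakis and
Hrushovski~\cite{CH}. No results from these papers are used.

The third section returns to $\Lambda$-structures. Let $U$ be a smooth connected
curve over a finite field, not necessarily complete, and let $K$ be its function
field. A \emph{$\Lambda_U$-curve} is a flat separated $U$-scheme $X$ of finite type,
whose generic fibre is geometrically integral of dimension one, together with
commuting $U$-endomorphisms $\psi_\p$, one for each closed point $\p$ of $U$, such
that $\psi_\p$ is the $N\p$-th power Frobenius map on the fibre over $\p$. Write
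$\bar X$ for the smooth projective curve over $\bar K$ birational to $X_{\bar K}$.

\begin{thm}
\label{thm-B}
For any $\Lambda_U$-curve $X$, exactly one of the following holds.
\begin{enumerate}
\item[(i)] The curve $\bar X$ has a model over a finite field such that, for almost
all $\p$, some iterate of $\psi_\p$ is an iterate of the Frobenius endomorphism of
the model.
\item[(ii)] There are a Drinfeld module over $\bar K$, of generic characteristic and
with complex multiplication, a finite group $\Gamma$ of automorphisms of it, and an
isomorphism $\bP^1/\Gamma\cong\bar X$, under which each non-constant $\psi_\p$ is
induced by a map $x\mapsto\varphi_\p(x)+b_\p$, where $\varphi_\p$ is an endomorphism
and $b_\p$ is a torsion point of the Drinfeld module.
\end{enumerate}
\end{thm}

Complex multiplication means here that the rank of the endomorphism ring equals the
rank of the Drinfeld module, so that the module has rank one over its endomorphism
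ring. Thus the objects of explicit class field theory over function fields are
characterized, among curves, by their Frobenius lifts alone. They disappear when no
place is left out:

\begin{cor}
\label{cor-C}
If $U$ is complete and $X\to U$ is surjective, then \textup{(i)} holds.
\end{cor}

So in relative dimension one, and over a complete base, a $\Lambda$-structure does
force geometric descent to a finite field. We do not know whether this remains true
in higher relative dimension. The cone constructed in the second section exists for
commuting dominant rational maps in any dimension, but the step that produces an
algebraic group depends on the Riemann--Hurwitz formula.

\section{Basics}

We write $s(h)$ for the separable degree of a map $h$ of curves. In characteristic
$p$, the only subfield over $k$ of $k(X)$ over which $k(X)$ is purely inseparable of
degree $q$ is $k(X)^q$. So every map is a relative Frobenius map followed by a
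separable one. It follows that a finite extension of function fields of curves has
only finitely many intermediate fields. It also follows, by the Riemann--Hurwitz
formula, that a curve admitting an endomorphism $h$ with $s(h)\geq 2$ has genus at
most $1$. If $\pi h'=h\pi$ for some map $\pi$, then the endomorphisms $h$ and $h'$
have the same degree and the same separable degree.

\begin{prop}
\label{prop-frob}
Let $\Phi$ be an endomorphism of a curve $X$ with $s(\Phi)=1$ and degree $q>1$. Then
$X$ has a model over $\bF_q$ whose Frobenius endomorphism is $\Phi$. Every
endomorphism that commutes with $\Phi$ is defined over $\bF_q$.
\end{prop}

\begin{proof}
Put $F=k(X)$. Since $\Phi^*F=F^q$, the formula $\sigma(x)=(\Phi^*)^{-1}(x^q)$ defines
an automorphism of $F$, which is the $q$-th power map on $k$. Let $D$ be the reduced
divisor of fixed points of an iterate of $\Phi$. By the Castelnuovo--Severi
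inequality, we can choose the iterate so that $D\neq 0$. The spaces $H^0(X,nD)$ are
stable under $\sigma$, and so by Lang's theorem they have bases of $\sigma$-invariant
elements. Therefore $F^\sigma$ is the function field of a model of $X$ over $\bF_q$,
and $\Phi^*$ is the $q$-th power map on it. An endomorphism that commutes with $\Phi$
commutes with $\sigma$ and hence preserves $F^\sigma$.
\end{proof}

\begin{prop}
\label{prop-aut}
Only finitely many automorphisms of a curve $X$ commute with a given endomorphism $f$
of degree at least $2$.
\end{prop}

\begin{proof}
They form a closed subgroup of the algebraic group $\Aut(X)$. If it is infinite, then
it contains the translation group $G$ for some identification $X=\bar G$. A
non-constant map that commutes with all translations is a translation, and so it has
degree $1$.
\end{proof}

By a \emph{coset} in a commutative algebraic group, we mean a translate of a
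one-dimensional connected smooth closed subgroup. Under an isogeny followed by a
translation, the image of a coset is a coset, and so is each irreducible component of
its preimage. The following stabilizer argument is familiar from proofs of the
Manin--Mumford conjecture (see~\cite{PR}, for example).

\begin{lemma}
\label{lemma-coset}
Let $a$ be an affine map of $G$ with $s(a)\geq 2$, acting diagonally on $G^n$. Then
any irreducible closed curve $Z\sub G^n$ with only finitely many images under the
iterates of $a$ is a coset.
\end{lemma}

\begin{proof}
We may replace $Z$ with one of its images and $a$ with an iterate, and so we may assume
$a(Z)=Z$. Some projection $Z\to G$ is non-constant. Therefore $a^m\colon Z\to Z$ has
separable degree $s(a)^m$, and its general fibre has $s(a)^m$ points. Any two of these
differ by an element $t$ of the finite kernel of the linear part of $a^m$ on $G^n$. If
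$Z+t\neq Z$, then $Z\cap(Z+t)$ is finite. So for a general fibre, all these differences
stabilize $Z$. Letting $m$ grow, we see that the stabilizer of $Z$ is infinite, and
hence $Z$ is an orbit of its reduced identity component.
\end{proof}

\begin{prop}
\label{prop-rigid}
Let $f$ be an endomorphism of a curve $X$ with $s(f)\geq 2$. Suppose that
$f\pi=\pi a$ for some map $\pi\colon\bar G\to X$ and some affine map $a$. Then $X$ has a
uniformization for which every endomorphism that commutes with $f$ is affine. Its
Galois group can be taken to contain no non-trivial translation.
\end{prop}

\begin{proof}
After replacing $G$ and $a$ with Frobenius twists, we may assume that $\pi$ is
separable, say of degree $n$. The Galois closure of $\pi$ is birational to an irreducible
component $Z$ of the $n$-fold fibre product of $G$ over $X$, and its Galois group acts on
$Z\sub G^n$ by permuting the coordinates. The fibre product has finitely many components,
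and $a$ maps each of them onto another. So $Z$ is a coset, by~\ref{lemma-coset}. Choose an
origin on $Z$. Then $Z$ is a one-dimensional group, on which the Galois group acts by affine
automorphisms. Let $G'$ be the quotient of $Z$ by the translations in the Galois group. We
obtain a uniformization $\pi'\colon\bar G'\to X$ whose group $\Gamma$ contains no
non-trivial translation.

Now suppose that $h$ commutes with $f$. The curve in $G\times G$ defined by
$h\pi(x)=\pi(y)$ is mapped into itself by $a$, and so its components are cosets,
again by~\ref{lemma-coset}. Let $W$ be a component of the curve $h\pi'(x)=\pi'(y)$ in
$G'\times G'$. The two maps $G\leftarrow Z\to G'$ lie over $X$ and are isogenies up to
translation. Therefore $W$ is also a coset.

If $(0,t)$ stabilizes $W$, then $\pi'(y+t)=\pi'(y)$ for all $y$. So translation by $t$
belongs to $\Gamma$, and we have $t=0$. Hence the first projection $W\to G'$ is injective on
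points. It is also separable, because it is obtained from $\pi'$ by base change. It is
therefore an isomorphism, and $W$ is the graph of an affine map that lifts $h$.
\end{proof}

\section{Necessary conditions for commutation}

We begin with a Galois-theoretic criterion for the hypothesis of~\ref{prop-rigid} to hold.

\begin{prop}
\label{prop-core}
Let $h$ be an endomorphism of a curve $Y$, of degree $d$ and with $s(h)\geq 2$. Extend $h^*$
to an automorphism $\tau$ of an algebraic closure of $L=k(Y)$, and put
$E=\bigcup_{n\geq 0}\tau^{-n}L$. Suppose that $E$ has a finite separable extension $E'$ such
that $\tau E'=E'$ and $[E':E]>(2d)^3$. Then we have $h\pi=\pi a$ for some map
$\pi\colon\bar G\to Y$ and some affine map $a$.
\end{prop}

\begin{proof}
We first descend to a cover of $Y$. Since $\tau E=E$, the Galois closure $N$ of $E'$ over $E$
satisfies $\tau N=N$. For some $n$, there is a Galois extension of $\tau^{-n}L$ of degree
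$[N:E]$ that generates $N$ over $E$. Applying $\tau^n$, we get a Galois extension $M$ of $L$ of
degree $[N:E]$ with $EM=N$. We also have $E\cdot\tau M=N$, and so for large $j$ we have
\[
\tau^{-j}L\cdot M=\tau^{-j}L\cdot\tau M.
\]
Put $D=L\cdot\tau^jM$. Then the equation above gives $D=L\cdot\tau D$. The extension $D/L$ is
Galois of degree at most $[N:E]$, and because $ED=N$, its degree is exactly $[N:E]$.

Let $C$ be the curve with function field $D$, and let $H$ be the Galois group of $C$ over $Y$.
As $\tau D\sub D$, the map $h$ lifts to an endomorphism $a$ of $C$. The restriction map
$\Gal(D/L)\to\Gal(\tau D/\tau L)$ is injective, since $D=L\cdot\tau D$, and it is therefore
bijective. In other words, there is an automorphism $\theta$ of $H$ such that
\begin{equation}
\label{eq-theta}
a\gamma=\theta(\gamma)a \qquad\text{for all }\gamma\in H.
\end{equation}

Since $s(a)\geq 2$, the genus of $C$ is at most $1$. If it is $1$, then $a$ is affine. So assume
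$C=\bP^1$, and let $\Sigma$ be the set of points whose $H$-orbit has at most $2d$ elements. If
$\Sigma$ contained three points, their common stabilizer would be trivial and of index at most
$(2d)^3$. This is impossible, and so $\#\Sigma\leq 2$.

Consider the points where the ramification index of $a$ exceeds its inseparable degree. By the
Riemann--Hurwitz formula, there are at least one and at most $2d-2$ of them, and
by~(\ref{eq-theta}), they are permuted by $H$. So $\Sigma$ is not empty. Similarly,
$a^{-1}(\Sigma)$ is stable under $H$ and has at most $2d$ elements, and so
$a^{-1}(\Sigma)\sub\Sigma$.

If $\Sigma$ has two elements, we may take them to be $0$ and $\infty$. Then $a(x)=cx^{\pm d}$,
which is an affine map of $\Gm$.

Otherwise we may take $\Sigma=\{\infty\}$. Then $a$ is a polynomial, and $H$ consists of maps
$x\mapsto\zeta x+v$. Let $V$ be the subgroup of translations. We claim that $\#V>2d$. This is
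clear if $V=H$. If not, then $H/V$ is a non-trivial cyclic group. A lift of a generator fixes a
point $x\neq\infty$, and the orbit of $x$ has at most $\#V$ elements. As $x\notin\Sigma$, the
claim follows. In particular, $k$ has characteristic $p>0$. Since $V$ is the set of elements of $H$
of order dividing $p$, we have $\theta(V)=V$. Now~(\ref{eq-theta}) says that for $v\in V$, the
difference $a(x+v)-a(x)$ does not depend on $x$. Hence the polynomial
\[
a(x+v)-a(x)-a(v)+a(0),
\]
which has degree at most $d$ in $v$, vanishes for all $v\in V$. So it is zero, and $a$ is an
affine map of $\Ga$.
\end{proof}

For the rest of this section, let $X$, $f$ and $g$ be as in theorem~\ref{thm-A}. Put $F=k(X)$ and
$\delta=\deg(fg)$, and let $F_\infty$ be the direct limit of copies of $F$ along $(fg)^*$. Then
$f^*$ and $g^*$ extend to commuting automorphisms of $F_\infty$. For $u=(m,n)\in\bZ^2$, put
\[
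T_u=(f^*)^m(g^*)^n, \qquad F_u=T_uF.
\]
Writing $e=(1,1)$, we see that $F_\infty$ is the increasing union of the fields $F_{-ne}$ and that
$[F_{-ne}:F]=\delta^n$. Every subfield that is finitely generated over $k$ lies in one of them.

For $N\leq\infty$, let $L_N(u)$ be the field generated by the $F_{nu}$ with $0\leq n\leq N$. Let $P$
be the set of $u\in\bZ^2$ for which $L_\infty(u)$ is finite over $F$. Equivalently, $u$ belongs to $P$
if there is an $m$ such that $F_{nu}\sub F_{-me}$ for all $n\geq 0$.

\begin{prop}
\label{prop-cone}
The set $P$ consists of the lattice points of a closed convex cone in the plane. This cone contains
$e$ in its interior, it is not the whole plane, and its two boundary rays pass through non-zero
lattice points.
\end{prop}

\begin{proof}
Clearly $P$ contains $(1,0)$ and $(0,1)$ but not $-e$. If $u,u'\in P$, with constants $m$ and $m'$ as
above, then
\[
F_{n(u+u')}\sub T_{nu}F_{-m'e}=T_{-m'e}F_{nu}\sub F_{-(m+m')e},
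\]
and so $u+u'\in P$. If $ru\in P$ for some $r\geq 1$, then $L_\infty(u)$ is generated by the finitely many
fields $T_{ju}L_\infty(ru)$ with $0\leq j<r$, and so $u\in P$. Let $\mathcal C$ be the closed convex cone
generated by $P$. It follows that every lattice point in the interior of $\mathcal C$ belongs to $P$. So
$\mathcal C$ is not the whole plane, and $e$ is an interior point.

Now fix an integer $r$ with $2^r>\delta$. We claim that
\begin{equation}
\label{eq-gap}
ru+e\in P \quad\text{implies}\quad u\in P.
\end{equation}
Suppose $ru+e\in P$. Then there are constants $m$ and $m'$ such that, for all $i\geq 0$ and $0\leq j<r$,
\[
F_{(ri+j)u}=T_{ju-ie}F_{i(ru+e)}\sub F_{ju-(i+m)e}\sub F_{-(i+m')e}.
\]
Therefore $[L_{rN}(u):F]\leq\delta^{N+m'}$ for all $N$. As $2^r>\delta$, the fields $L_N(u)$ cannot be
strictly increasing. So we have $L_{N+1}(u)=L_N(u)$ for some $N$. But then $T_u$ maps $L_N(u)$ into itself,
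and $L_\infty(u)=L_N(u)$. This proves~(\ref{eq-gap}).

Choose $\epsilon>0$ such that the closed disc of radius $\epsilon$ around $e/r$ lies in the interior of
$\mathcal C$. If $u$ is a lattice point within distance $\epsilon$ of $\mathcal C$, then $ru+e$ is in the
interior, and so $u\in P$ by~(\ref{eq-gap}). Thus $P=\mathcal C\cap\bZ^2$, and every other lattice point is
at distance more than $\epsilon$ from $\mathcal C$. A ray of irrational slope has lattice points arbitrarily
close to it on either side, and so it cannot be a boundary ray.
\end{proof}

For $u=(m,n)\in P$, the field $L_\infty(u)$ is mapped into itself by $f^*$, $g^*$ and $T_u$. So it is the
function field of a curve $Y_u$ over $X$, to which $f$ and $g$ lift, and on which $T_u$ defines an
endomorphism $h_u$ that commutes with them. We have
\begin{equation}
\label{eq-degrees}
\deg(h_u)=\deg(f)^m\deg(g)^n,\qquad s(h_u)=s(f)^ms(g)^n.
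\end{equation}

\begin{prop}
\label{prop-insep}
If $s(h_u)=1$ for some non-zero $u\in P$, then \textup{(a)} or \textup{(b)} holds.
\end{prop}

\begin{proof}
Put $L=L_\infty(u)$ and $q=\deg(h_u)$. Then $T_uL=L^q$, and so $\sigma(x)=T_u^{-1}(x^q)$ is an automorphism
of $L$ that commutes with $T_e$. For large $n$, we have $T_{ne}L\sub F\sub L$. Since $\sigma$ permutes the
finitely many fields between $T_{ne}L$ and $L$, some power $\sigma^j$ with $j\geq 1$ preserves $F$. Then
$T_{ju}F=F^{q^j}$, and so $T_{ju}$ defines an endomorphism $\Phi$ of $X$ that has separable degree $1$ and
commutes with $f$ and $g$.

If $q>1$, then (b) holds by~\ref{prop-frob}. If $q=1$, then $\Phi$ has finite order by~\ref{prop-aut}. So we
have $f^mg^n=1$ for some $(m,n)\neq 0$. As $f$ and $g$ have degree at least $2$, the exponents are non-zero and
have opposite signs, and (a) holds.
\end{proof}

\begin{prop}
\label{prop-boundary}
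Let $u$ be a non-zero lattice point on the boundary of the cone. Put $L=L_\infty(u)$ and
$E=\bigcup_{n\geq 0}T_{-nu}L$. Then $F_\infty$ has infinite degree over $E$, and it is an increasing union of
finite extensions $E'$ of $E$ with $T_uE'=E'$.
\end{prop}

\begin{proof}
The fields $L_m=T_{-me}L$ increase with $m$, their union is $F_\infty$, and we have $T_uL_m\sub L_m$. Put
$E'=EL_m$. Then $T_uE'\sub E'$. Since $T_uE=E$, both sides have the same finite degree over $E$, and so they are
equal.

Suppose that $EL_m=F_\infty$ for some $m$. Then $F_\infty$ is the increasing union over $n$ of the fields
$T_{-nu}L_m$. So for some $n\geq 1$, we have $T_{-e}L_m\sub T_{-nu}L_m$, which is to say that $T_{nu-e}$ maps
$L_m$ into itself. Hence $nu-e\in P$. But then $nu=(nu-e)+e$ lies in the interior of the cone, which is a
contradiction.
\end{proof}

We can now finish the proof of theorem~\ref{thm-A}. By~\ref{prop-insep}, we may assume that $s(h_u)\geq 2$ for all
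non-zero $u\in P$. In particular, $s(f)\geq 2$. By~\ref{prop-cone}, we can choose a non-zero point of $P$ on each
boundary ray. By~(\ref{eq-degrees}), these two points cannot lie in opposite directions, and so they are linearly
independent.

We claim that one of them, say $u$, has the property that the extension $F_\infty/E$ of~\ref{prop-boundary} is
separable. If the endomorphisms attached to both points are separable, then by~(\ref{eq-degrees}) so are $f$ and $g$,
and hence $F_\infty/F$ is separable. Otherwise, choose $u$ such that $h_u$ is inseparable. Then $T_uL\sub L^p$, and so
every element of $L$ has a $p$-th root in $T_{-u}L$. Therefore $E$ is perfect, and the claim follows.

Extend $T_u$ to an algebraic closure of $F_\infty$. By~\ref{prop-boundary}, the hypothesis of~\ref{prop-core} holds for
$h_u$. Then~\ref{prop-rigid}, applied to $h_u$, gives a map $\bar G\to Y_u$ under which $f$ lifts to an affine map.
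Compose it with $Y_u\to X$, and apply~\ref{prop-rigid} once more, this time to $f$. We obtain a uniformization of $X$ for
which both $f$ and $g$ are affine. This is (c).

\subsection{}
{\em Remark.}
The boundary of the cone need not be visible in the given pair. For $f=x^6$ and $g=x^{12}$ in characteristic zero, it
is spanned by the maps $f^{-1}g=x^2$ and $f^2g^{-1}=x^3$. Observe also that the proofs of~\ref{prop-cone}
and~\ref{prop-boundary} do not use that $F$ has transcendence degree one.

\section{Explicit $\Lambda$-curves}

Let $X$ be a $\Lambda_U$-curve, and let $p$ be the characteristic of $K$. We will say that something holds for almost all
$w$ if it holds for all places $w$ of $\bar K$ outside those above a finite set of primes of $K$. The prime below $w$ will
be denoted by $\p$.

Any curve $Z$ over $\bar K$ spreads out to a smooth family over an open subset of a finite cover of $U$. For almost all $w$,
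this gives a curve $Z_w$ over the residue field, and an extension $w_Z$ of $w$ to $\bar K(Z)$ whose residue field is the
function field of $Z_w$. We say that a map $h\colon Z\to Z'$ has good reduction at $w$ if $w_Z$ restricts to $w_{Z'}$. In that
case, it induces a map $h_w\colon Z_w\to Z'_w$. A fixed map $h$ has good reduction at almost all $w$, with $\deg(h_w)=\deg(h)$
and $s(h_w)=s(h)$. The equality of degrees implies that $w_Z$ is the only extension of $w_{Z'}$.

For almost all $w$, the valuation $w_{\bar X}$ is the one defined by the fibre of $X$. Therefore $\psi_\p$ defines an
endomorphism of $\bar X$, of degree at least $2$, which has good reduction at $w$ and reduces to the Frobenius map.

\begin{prop}
\label{prop-additive}
Suppose that $s(\psi_\p)\geq 2$ for infinitely many $\p$. Then $\bar X$ has a uniformization $\pi$ by $\Ga$, whose group
$\Gamma$ contains no non-trivial translation, and for which each non-constant $\psi_\p$ lifts to an affine map $a_\p$. For
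almost all $w$, the map $a_\p$ has good reduction at $w$, and $s((a_\p)_w)=1$.
\end{prop}

\begin{proof}
Fix $f=\psi_\q$ with $s(f)\geq 2$. Choose $w$ such that $s(\psi_\p)\geq 2$, such that $f$ and $\psi_\p$ have good reduction,
and such that $s(f_w)\geq 2$ and $s((\psi_\p)_w)=1$. Suppose that (a) or (b) holds for $f$ and $\psi_\p$. Comparing separable
degrees, we see that
\[
f^m=\Phi\psi_\p^n \qquad\text{or}\qquad \psi_\p^n=\Phi f^m
\]
for some $m,n\geq 1$ and some map $\Phi$ with $s(\Phi)=1$. This equation shows that $\Phi$ has good reduction at $w$. Its
reduction is again purely inseparable, and so $s(f_w)=1$, which is false. Therefore (c) holds. By~\ref{prop-rigid}, there is a
uniformization $\pi\colon\bar G\to\bar X$, without translations in its group, under which each non-constant $\psi_\p$ lifts to an
affine map $a_\p$.

For almost all $w$, the valuation $w_{\bar G}$ is the only extension of $w_{\bar X}$. Since $\pi a_\p=\psi_\p\pi$, it follows that
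$a_\p$ has good reduction at $w$ and that $s((a_\p)_w)=1$.

Suppose that $G$ is $\Gm$ or an elliptic curve. Then for almost all $w$, reduction is injective on the torsion points of $G$. This is
standard for torsion of order prime to $p$, and for torsion of $p$-power order it holds as soon as $G$ and its reduction have the same
$p$-rank. So the kernel of the linear part of $a_\p$ has no non-zero points, and we have $s(\psi_\p)=1$ for almost all $\p$. This is
contrary to our assumption, and therefore $G=\Ga$.
\end{proof}

We will use the following facts about Drinfeld modules. An additive polynomial $\varphi$ over $\bar K$ of degree at least $2$ makes
$\Ga$ a Drinfeld $\bF_p[T]$-module, with $T$ acting as $\varphi$. It has generic characteristic if $\varphi'(0)$ is transcendental
over $\bF_p$. In that case, its endomorphism ring $R$ is a commutative domain which is finite over $\bF_p[T]$, the fraction field of $R$
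has only one place at which $T$ has a pole, and the derivative gives an embedding $R\to\bar K$ (see~\cite[ch.~4]{Goss}). If the
Drinfeld module and its endomorphisms are defined over a finite extension $K'$ of $K$, and if $\ell$ is a prime of $\bF_p[T]$, then the
commutant of the absolute Galois group of $K'$ on the rational $\ell$-adic Tate module is $R\otimes_{\bF_p[T]}\bF_p(T)_\ell$. This is the
Tate conjecture for Drinfeld modules, a theorem of Taguchi~\cite{Taguchi} and Tamagawa~\cite{Tamagawa}.

\begin{prop}
\label{prop-drinfeld}
If $s(\psi_\p)\geq 2$ for infinitely many $\p$, then \textup{(ii)} holds.
\end{prop}

\begin{proof}
With the notation of~\ref{prop-additive}, write $a_\p(x)=\varphi_\p(x)+b_\p$, where
\[
\varphi_\p(x)=c_\p x^{i_\p}+\dots+c'_\p x^{d_\p}
\]
is additive, $c_\p c'_\p\neq 0$, and $i_\p\leq d_\p$. Thus $s(\psi_\p)=d_\p/i_\p$. The maps $a_\p a_\q$ and $a_\q a_\p$ lift the same
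endomorphism, and so they differ by an element of $\Gamma$. Hence $\varphi_\p\varphi_\q=\zeta\varphi_\q\varphi_\p$ for some root of unity
$\zeta$. Comparing the lowest and the highest terms gives
\begin{equation}
\label{eq-coeffs}
c_\q^{\,i_\p-1}=\zeta\,c_\p^{\,i_\q-1},\qquad (c'_\q)^{d_\p-1}=\zeta\,(c'_\p)^{d_\q-1}.
\end{equation}

Fix any $\q$ with $i_\q<d_\q$. For almost all $w$, the elements $c_\q$ and $c'_\q$ are units, and hence so is $c'_\p$. Also, $\varphi_\p$ has
integral coefficients and reduces to a monomial. So if $i_\p<d_\p$, as happens for infinitely many $\p$, then $c_\p$ is not a unit at $w$.
This has two consequences: $c_\p$ is transcendental over $\bF_p$, and $i_\q=1$, by~(\ref{eq-coeffs}).

As $\q$ was arbitrary, we can now choose it so that $1=i_\q<d_\q$ and $c_\q$ is transcendental. Then~(\ref{eq-coeffs}) gives $i_\p=1$ and
$\zeta=1$ whenever $\psi_\p$ is non-constant. So $\varphi_\q$ defines a Drinfeld module of generic characteristic, and its endomorphism ring $R$
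contains every $\varphi_\p$.

The group $\Gamma$ embeds in $\bar K^*$, and so it is cyclic. If it is non-trivial, take its fixed point as the origin. For $\gamma\in\Gamma$,
we have $a_\p\gamma=\gamma'a_\p$ with $\gamma'\in\Gamma$, and comparing derivatives gives $\gamma'=\gamma$. Therefore $\Gamma\sub R^*$ and
$b_\p=0$. If $\Gamma$ is trivial, take a fixed point of $a_\q$ as the origin. Then $b_\p$ is fixed by $\varphi_\q$, and so it is a torsion point.

It remains to show that the Drinfeld module has complex multiplication. Let $K'$ be a finite extension of $K$ over which $\pi$ and all elements
of $R$ are defined. Let $Q=(N\p)^m$ be the order of the residue field of $K'$ at $w$. For almost all $w$, the map $\pi_w$ is Galois with group
$\Gamma$, and both $x^Q$ and the reduction of $a_\p^m$ lift the $Q$-th power Frobenius map of $\bar X_w$. So $x^Q$ is the reduction of an element
$\gamma\varphi_\p^m$ of $R$. Now fix $\ell$ and put $R_\ell=R\otimes_{\bF_p[T]}\bF_p(T)_\ell$. We have shown that almost all Frobenius elements act on
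the rational Tate module through $R_\ell$. By Chebotarev's theorem, so does the whole Galois group. By the Tate conjecture, $R_\ell$ is then its own
commutant. Since $R_\ell$ is a product of fields, the rational Tate module is free of rank one over it, as required.
\end{proof}

To finish the proof of theorem~\ref{thm-B}, suppose that $s(\psi_\p)=1$ and $\deg(\psi_\p)\geq 2$ for almost all $\p$. By~\ref{prop-frob}, one such
$\psi_\q$ is the Frobenius map $\Phi$ of a model of $\bar X$ over a finite field. For any other, some iterate $\psi_\p^m$ has the same degree as some
$\Phi^n$, and so we have $\psi_\p^m=\alpha\Phi^n$ for an automorphism $\alpha$. Since $\alpha$ commutes with $\Phi$, it has finite order,
by~\ref{prop-aut}. So (i) holds. In the remaining case, (ii) holds by~\ref{prop-drinfeld}. Finally, the two cases exclude each other, because in (ii)
every non-constant $\psi_\p$ is separable.

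\begin{proof}[Proof of corollary~\ref{cor-C}]
Suppose that (ii) holds, and view $R$ as a subring of $\bar K$ by means of the derivative. Let $w$ be a place of $\bar K$ at which $T$ has a pole. Then
every element of $R$ that is transcendental over $\bF_p$ has a pole at $w$. Since $U$ is complete, $w$ lies above a closed point $\p$ of $U$. The fibre
$X_\p$ is non-empty, and so by flatness it has dimension one. As $\psi_\p$ is the Frobenius map on $X_\p$, it is neither constant nor of finite order on
the generic fibre. Therefore the derivative $c$ of $a_\p$ is transcendental, and $|c|_w>1$. Away from the branch points of $\pi$ and the image of
$\infty$, a point of period $n$ has multiplier $c^n$ times a root of unity. So all but finitely many periodic points of $\psi_\p$ are repelling at $w$.

On the other hand, by flatness, each closed point $y$ of $X_\p$ lifts to a point $x\in X(O)$, where $O$ is the ring of integers of a finite extension of
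the completion $K_\p$. Let $\m$ be its maximal ideal. For a function $z$ regular at $y$, we have $\psi_\p^*z\equiv z^{N\p}\bmod\p$. It follows that if two
points of $X(O)$ are congruent modulo $\m^n$, with $n\geq 1$, then their images under $\psi_\p$ are congruent modulo $\m^{n+1}$. Hence some iterate of
$\psi_\p$ is a contraction of the residue class of $x$, and it has a fixed point $x_y$ that attracts the whole class.

The points $x_y$ are distinct, and so almost all of them are smooth points of the generic fibre. For these, the residue class is uncountable. But a
repelling fixed point attracts only the countably many points that eventually land on it. So infinitely many periodic points of $\psi_\p$ are not
repelling, which is a contradiction.
\end{proof}

\subsection{}
{\em Remark.}
Both cases of theorem~\ref{thm-B} occur on the affine line over $\bF_q[t]$. For (i), take $\psi_\p(x)=x^{N\p}$. For (ii), fix $n\geq 1$, put $T=t^n$, and
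consider the Carlitz $\bF_q[T]$-module, on which $T$ acts as $x^q+t^nx$. A monic prime $\varpi$ of $\bF_q[T]$ acts by a polynomial congruent to
$x^{N\varpi}$ modulo $\varpi$ (see~\cite[ch.~3]{Goss}). So we obtain a $\Lambda$-structure by letting $\psi_\p$ be the action of the monic generator of the
norm of $\p$ to $\bF_q[T]$. The finite fixed points of $\psi_{(t)}$ have multiplier $t^n$, and so these structures are pairwise non-isomorphic. Thus the
finiteness in Clauwens's theorem does not carry over to function fields.

\end{document}
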